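\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Reals}{\mathbb{R}}
\DeclareMathOperator{\spa}{sp}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\lev}{lev}

\title{Which Spaces Have Sparse Steiner Spanners?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steiner $(1+\eps)$-spanners of near-linear size are known in Euclidean, hyperbolic, doubling and planar metrics, each time through a decomposition tailored to the space. We characterise the metric spaces in which they exist. There is a single obstruction: a dense graph of point pairs whose near-shortest paths have little overlap. When it is absent, the space also has two-hop Steiner spanners of near-linear size and $(1+\eps)$-tree covers with $n^{o(1)}$ trees. Thus these three structures are equivalent in every metric space.

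Quantitatively, if all point sets have Steiner $(1+\eps)$-spanners with $s$ edges per point, then all $n$-point sets have two-hop Steiner spanners of stretch $(1+\eps)^{\Oh(k)}$ with $n^{1/k}\operatorname{poly}(s,\log(n/\eps))$ edges per point. A factor $n^{\Omega(1/k)}$ is necessary. In finite spaces the dependence on $s$ is quadratic, which is optimal.

The method also gives new spanners. Every three-dimensional Hadamard manifold, with no lower bound on its curvature, has Steiner $(1+\eps)$-spanners with $\widetilde\Oh(n/\eps^2)$ edges, whereas in dimension four $\Omega(n^2)$ edges can be required. Weighted $K_h$-minor-free graphs have $(1+\eps)$-approximate hub labels of size $\Oh(h^2\log h\cdot\eps^{-1}\log^3 n)$, and the exponent of $h$ is optimal.
\end{abstract}

\section{Introduction}
What does a space have to look like for its distances to be captured by sparse networks? Let $P$ be a set of $n$ points in a metric space $X$. A \emph{Steiner $\tau$-spanner} for $P$ is a graph on $P$ and further points of $X$, with edges weighted by distance, in which any $p,q\in P$ are joined by a path of length at most $\tau|pq|$. We are interested in stretch $\tau=1+\eps$.

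In $d$-dimensional Euclidean space the optimal number of edges is about $\eps^{(1-d)/2}n$~\cite{LS19,BT22,CCL24a}. Kisfaludi-Bak and van Wordragen~\cite{KW25} obtained the same bound, up to a factor $\log(1/\eps)$, in spherical and hyperbolic space. Linear or near-linear size is also known for doubling metrics~\cite{BFN22}, Gromov-hyperbolic spaces of bounded local geometry~\cite{KL06}, hyperbolic and polyhedral surfaces~\cite{KW26,BKK25}, and planar and minor-free graphs~\cite{CCL23,CCL24b}. The constructions use quadtrees, nets, separators or partitions specific to each setting. In~\cite{KW25} the authors ask for the optimal trade-off between size and stretch in non-Euclidean spaces. Outside the list above, even its qualitative version has had no answer.

\begin{question}\label{q:which}
Which metric spaces have Steiner $(1+\eps)$-spanners of near-linear size?
\end{question}

Many applications need more than sparsity. A \emph{hub labelling}~\cite{CHKZ03} of size $L$ and stretch $\tau$ gives every $p\in P$ a set of at most $L$ points of $X$, its \emph{hubs}, such that any two points $p,q\in P$ share a hub $z$ with $|pz|+|zq|\le\tau|pq|$. This is a two-hop Steiner spanner, like the bipartite spanners behind the nearest neighbour data structures of~\cite{KW25}. A \emph{tree cover}~\cite{ADM95,BFN22} of stretch $\tau$ is a set of geometric trees containing $P$, one of which has a path of length at most $\tau|pq|$ for each pair $p,q$. Both structures immediately give sparse Steiner spanners. No general converse seems to be known, and a single sparse spanner certainly need not be of any help: it could be an expander. In the hyperbolic plane, bipartite spanners provably have a worse dependence on $\eps$ than unrestricted ones~\cite{KW25}.

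\begin{question}\label{q:equiv}
If all point sets in a space have sparse Steiner spanners, must they have small hub labellings and small tree covers?
\end{question}

A concrete test case, raised in~\cite{KW25}, is that of Riemannian manifolds of non-constant curvature. The natural common generalisation of Euclidean and hyperbolic space is a \emph{Hadamard manifold}: one that is complete, simply connected and of non-positive sectional curvature. Without a lower curvature bound, there is no scale below which these are uniformly doubling. In dimension three they have Nagata dimension three~\cite{JL22,PS26}, which gives tree covers whose stretch is a large constant~\cite{LPTT26}. We are not aware of any subquadratic bound for stretch $1+\eps$.

\begin{question}\label{q:hadamard}
In which dimensions do all Hadamard manifolds have Steiner $(1+\eps)$-spanners of near-linear size?
\end{question}

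\paragraph*{Our contribution}
We answer all three questions. Fix a metric space $X$ and consider all sets of at most $n$ points in it. For stretch $1+\eps$, let $\spa_\eps(n)$ be the worst-case number of edges per input point needed by a Steiner spanner, $\hub_\eps(n)$ the worst-case size needed by a hub labelling, and $\tc_\eps(n)$ the worst-case number of trees needed by a tree cover.

A fourth quantity describes the obstruction. The \emph{lens} of two points is
\[ I_\eps(x,y)=\{z\in X: |xz|+|zy|\le(1+\eps)|xy|\}. \]
A \emph{demand graph} of order $m$ consists of points $a_1,\dots,a_m,b_1,\dots,b_m\in X$, not necessarily distinct, and a bipartite graph $F\subseteq[m]\times[m]$ on their indices. The lens of a demand $(i,j)\in F$ is $I_\eps(a_i,b_j)$. The \emph{overlap} of $F$ is the largest size of a matching in $F$ whose lenses have a common point. The \emph{lens density} $\sigma_\eps(n)$ is the maximum of $|F|/(t^2m)$ over non-empty demand graphs $F$ of order $m\le n$, where $t$ is the overlap of $F$.

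\begin{theorem}\label{thm:main}
Let $X$ be any metric space. If one of $\spa_\eps(n)$, $\hub_\eps(n)$, $\tc_\eps(n)$ and $\sigma_\eps(n)$ is $n^{o(1)}$ for every fixed $\eps>0$, then all four are. If one of them is bounded by a polynomial in $\eps^{-1}\log n$ for $\eps\in(0,1]$ and $n\ge2$, then all four are.
\end{theorem}

This answers Questions~\ref{q:which} and~\ref{q:equiv}. It follows from a trade-off in which all hidden constants are absolute.

\begin{theorem}\label{thm:tradeoff}
Let $\eps\in(0,1]$, let $n\ge2$ and $k\ge1$ be integers, and let $\sigma=\sigma_\eps(n)$. Then $\sigma\le2\spa_\eps(2n)+2$, and every set of at most $n$ points of $X$ has a hub labelling
\begin{enumerate}
\item[(i)] of stretch $(1+\eps)^{3(k-1)}$ and size $\Oh(kn^{1/k}\sigma^5\log^{13}(n/\eps))$;
\item[(ii)] of stretch $(1+\eps)^{k-1}$ and size $\Oh(kn^{1/k}\sigma^2\log^4N)$, if $X$ has $N\ge n$ points. Here $\eps=0$ is allowed.
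\end{enumerate}
\end{theorem}

Both the square and the dependence on $n$ are needed.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(i)] For every $c\in(0,1)$ there are $\eps>0$ and arbitrarily large weighted graphs with $N$ vertices and $\Oh_c(N)$ edges whose metrics have $\spa_0(N)=\Oh_c(\sqrt N)$ and $\hub_\eps(N)\ge N^{1-c}$.
\item[(ii)] For every $k\ge2$ and $\eps\in(0,1/k]$ there are arbitrarily large $n$-point metric spaces with $\spa_\eps(n)=\Oh(k)$ and $\hub_{k\eps}(n)\ge\frac12n^{1/(13k)}$.
\end{enumerate}
\end{theorem}

The characterisation turns the construction of a spanner into an extremal problem: one only has to show that the lenses of a dense graph overlap. Topology can do this without providing any decomposition of the space, and this answers Question~\ref{q:hadamard}.

\begin{theorem}\label{thm:hadamard}
Let $X$ be a Hadamard manifold of dimension at most three, or any CAT(0) space with a continuous injection into $\Reals^3$. For $\eps\in(0,\frac12]$, any $n\ge2$ points of $X$ have a tree cover of stretch $1+\eps$ with $T=\Oh(\eps^{-2}\log\frac1\eps\cdot\log^8n)$ trees, and hence a Steiner $(1+\eps)$-spanner with at most $2Tn$ edges. The constant does not depend on $X$.

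For every $d\ge4$ and $\tau<\sqrt2$, Steiner $\tau$-spanners in the $d$-dimensional Hadamard manifold $\Hyp^2\times\Hyp^{d-2}$ can require $\Omega(n^2)$ edges.
\end{theorem}

Our second application is to weighted $K_h$-minor-free graphs. Approximate distance labels for these were obtained by Abraham and Gavoille~\cite{AG06} through the graph minor structure theorem. A recent decomposition~\cite{SPD26} gives, in near-linear time, distance oracles with $\operatorname{poly}(h)\,\eps^{-1}\log^7n$ space per vertex. The tree covers of~\cite{CCL24b} have size independent of $n$ but exponential in $1/\eps$. We determine the exponent of $h$ for hub labellings, using only the edge density of minor-free graphs.

\begin{theorem}\label{thm:minor}
For $\eps\in(0,\frac12]$, any $n\ge2$ vertices of a connected weighted $K_h$-minor-free graph have a hub labelling of stretch $1+\eps$ and size $\Oh(h^2\log h\cdot\eps^{-1}\log^3n)$. It can be computed deterministically in polynomial time. For no $c>0$ and no function $f$ is size $h^{2-c}f(\eps)\,n^{o(1)}$ always possible.
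\end{theorem}

The generality has a price. Our bounds carry logarithmic factors in $n$, and they do not recover the optimal power of $\eps$ in the spaces where it is known.

\subsection{Technical overview and key ideas}
The construction of the hubs follows the pattern of the distance oracles of Thorup and Zwick~\cite{TZ05}. There are sets $Y_0=P,Y_1,Y_2,\dots$ of decreasing size, and each point stores those points of $Y_i$ that are not made redundant by $Y_{i+1}$. In~\cite{TZ05}, a point $y$ is redundant for $x$ if the next set has a point closer to $x$. We require instead that the next set has a point \emph{on the way} from $x$ to $y$, meaning in their lens. Moving up a level then costs only a factor $1+\eps$. The sets can no longer be random subsets of $P$. We choose them greedily, and for this we need to find points that lie in many lenses.

\subparagraph{Finding popular points.}
Suppose that no point lies in many of the lenses. We sample a demand graph, as in the probabilistic proof of the crossing lemma and the method of Clarkson and Shor~\cite{CS89}. At the right sampling rate it is still dense but has small overlap, so its endpoints have no sparse Steiner spanner. This is why the hypothesis is needed for all point sets.

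\subparagraph{Infinite spaces.}
Bounding the overlap takes a union bound over $X$. An infinite space could contain Steiner points tailored to each sample. We show that a space with too many essentially different points contains a dense demand graph of small overlap for a different reason: it realises a random bipartite graph.

\subparagraph{Topology.}
In three dimensions, a dense graph has two linked cycles, so a geodesic of one pierces a disk spanned by the other. In non-positive curvature this disk is a union of triangles with small nets, and a net point near the piercing lies in the lens of the geodesic. In a minor-free graph, dense demands force two shortest paths to meet.

\subparagraph{Organisation.}
Section~\ref{sec:prelim} fixes notation and converts labels into trees. Section~\ref{sec:general} proves Theorems~\ref{thm:main} and~\ref{thm:tradeoff}, Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:apps} contains the applications. Section~\ref{sec:conclusion} lists open problems.

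\section{Preliminaries}\label{sec:prelim}
We write $|pq|$ for the distance in $X$, $\log$ for the binary logarithm and $[m]=\{1,\dots,m\}$. Throughout, $n\ge2$. The two sides of a demand graph are disjoint copies of $[m]$, and two demands are \emph{independent} if they share no index. A single demand shows that $\sigma_\eps(n)\ge1$.

\paragraph{Tree covers.}
A \emph{geometric tree} for $P$ has its nodes placed at points of $X$, with a designated node for each point of $P$, and each edge has the distance between its ends as its length. Several nodes may have the same location. Removing Steiner nodes of degree one and shortcutting those of degree two leaves at most $2|P|$ edges, so
\begin{equation}\label{eq:sptc}
\spa_\eps(n)\le2\tc_\eps(n).
\end{equation}
Recursively using the centroid of each tree as a hub gives $\hub_\eps(n)=\Oh(\tc_\eps(n)\log n)$. For the other direction we use the familiar separation of scales, as in~\cite{BFN22,CCL23}.

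\begin{lemma}\label{lem:trees}
Let $|P|\le n$, $\tau\in[1,2]$ and $\gamma\in(0,\frac12]$. Suppose that for each $r>0$ we can give every point of $P$ at most $L$ hubs, such that any distinct $p,q\in P$ with $|pq|\le2r$ share a hub $z$ with $|pz|+|zq|\le\tau|pq|+\gamma r$. Then $P$ has a tree cover of stretch $\tau+14\gamma$ with $\Oh(L\log n\log\frac1\gamma)$ trees.
\end{lemma}
\begin{proof}
At scale $r$ we may discard the hubs that are farther than $5r$ from their point. We use as scales the powers of two between the smallest distance in $P$ and twice the largest. Split them into $g=\lceil\log(11/\gamma)\rceil$ classes by their exponent modulo $g$.

For one class, we grow a random forest whose trees are rooted at points of $P$. Start from singletons and process the scales in increasing order. At scale $r$, order all hubs of that scale at random, and let each root that has a hub choose its first one. For each chosen hub $z$, create a node at $z$, join it to the roots that chose it, and make one of those roots the root of the merged tree. After the last scale, connect the trees arbitrarily. When scale $r$ begins, every point of $P$ is within tree distance $\gamma r$ of its root. This follows by induction, since afterwards the distance is at most $\gamma r+10r\le\gamma2^gr$.

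Let $r/2<|pq|\le r$, and let $p',q'$ be the roots of $p,q$ when scale $r$ begins. If $p'=q'$, then $p$ and $q$ have tree distance at most $2\gamma r$. Otherwise $|p'q'|\le|pq|+2\gamma r\le2r$, and with probability at least $1/(2L)$ both roots choose their guaranteed common hub. In that case the tree distance of $p$ and $q$ is at most
\[ 2\gamma r+\tau(|pq|+2\gamma r)+\gamma r\le(\tau+14\gamma)|pq|. \]
With $\lceil4L\ln n\rceil$ independent trees per class, each pair fails with probability at most $n^{-2}$.
\end{proof}

\section{General metric spaces}\label{sec:general}
\subsection{The obstruction}
Euclidean lower bounds for Steiner spanners rest on the fact that spanner paths are confined to thin ellipsoids~\cite{LS19,BT22}. The next lemma is a metric form of this argument.

\begin{lemma}\label{lem:obstruction}
Let $F$ be a demand graph of order $m$ and overlap $t$. If its points have a Steiner $(1+\eps)$-spanner with $E$ edges, then $|F|\le t^2E+2tm$. In particular, $\sigma_\eps(n)\le2\spa_\eps(2n)+2$.
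\end{lemma}
\begin{proof}
For a vertex $v$ of the spanner, the demands whose lens contains $v$ have no matching larger than $t$. By K\H{o}nig's theorem there are $A_v,B_v\subseteq[m]$ with $|A_v|+|B_v|\le t$ such that each of these demands $(i,j)$ has $i\in A_v$ or $j\in B_v$.

At most $2tm$ demands $(i,j)$ have $j\in B_{a_i}$ or $i\in A_{b_j}$. Take any other demand and a shortest spanner path from $a_i$ to $b_j$. All its vertices lie in the lens. Since $i\in A_{a_i}$ and $i\notin A_{b_j}$, the path has an edge $uv$ with $i\in A_u$ and $i\notin A_v$, and therefore $j\in B_v$. Charge the demand to this edge. An edge is charged at most $|A_u||B_v|+|A_v||B_u|\le t^2$ times.
\end{proof}

\subsection{Hub labellings from popular points}
In this subsection we allow additive error as well. Fix $\eps,\eta\ge0$ and use the lenses
\[ I(x,y)=\{z\in X:|xz|+|zy|\le(1+\eps)|xy|+\eta\}. \]
An \emph{$L$-rich set} is a non-empty $U\subseteq P\times Y$, where $P,Y\subseteq X$ have at most $n$ points each, such that every $x\in P$ is the first entry of either no pair or at least $L$ pairs of $U$. For $\beta\ge1$, we say that $X$ is \emph{$\beta$-crowded} for $(\eps,\eta)$ if for every $L\ge\beta$ and every $L$-rich set $U\subseteq P\times Y$, some point of $X$ lies in the lenses of at least a fraction $L/(\beta|Y|)$ of $U$.

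\begin{lemma}\label{lem:hierarchy}
Let $X$ be $\beta$-crowded for $(\eps,\eta)$, let $|P|\le n$ and let $k\ge1$. We can give every point of $P$ at most $3\beta kn^{1/k}\log n$ hubs, such that any $p,q\in P$ share a hub $z$ with
\[ |pz|+|zq|\le(1+\eps)^{k-1}\bigl(|pq|+(k-1)\eta\bigr). \]
\end{lemma}
\begin{proof}
Let $L=3\beta n^{1/k}\log n$ and $Y_0=P$. Given $Y_i$, we build $Y_{i+1}$ starting from the empty set. Say that $x\in P$ \emph{sees} $y\in Y_i$ if $I(x,y)\cap Y_{i+1}=\emptyset$. Let $U$ consist of the pairs $(x,y)$ where $x$ sees $y$ and sees more than $L$ points in total. While $U$ is non-empty, add to $Y_{i+1}$ a point that lies in the most lenses of $U$.

If a step is taken at all, then $\phi=L/(\beta|Y_i|)<1$. Every step removes at least a fraction $\phi$ of $U$, and no pair ever enters $U$. Initially $|U|\le n^2$, so
\[ |Y_{i+1}|\le\frac{2\ln n}{\phi}+1\le\frac{3\log n}{\phi}=\frac{|Y_i|}{n^{1/k}}. \]
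Thus $|Y_{k-1}|\le n^{1/k}\le L$ and $Y_k=\emptyset$. The hubs of $x$ are the points that it sees in $Y_0,\dots,Y_{k-1}$ at the end. There are at most $kL$ of them.

Given $p,q$, start with $z_0=p\in Y_0$. If both $p$ and $q$ see $z_i\in Y_i$, stop. Otherwise, say that $p$ does not, and take $z_{i+1}\in I(p,z_i)\cap Y_{i+1}$. Then
\[ |pz_{i+1}|+|z_{i+1}q|\le|pz_{i+1}|+|z_{i+1}z_i|+|z_iq|\le(1+\eps)\bigl(|pz_i|+|z_iq|\bigr)+\eta. \]
Since $Y_k=\emptyset$, we stop at a common hub after at most $k-1$ steps.
\end{proof}

\paragraph{Sampling a demand graph $F(U,m)$.}
All our proofs of crowdedness use the same experiment. Let $U\subseteq P\times Y$ be $L$-rich, write $\deg x$ for the number of pairs with first entry $x$, and let $\rho=L/|Y|\le1$. Choose $a_1,\dots,a_m\in P$ with probabilities $\deg x/|U|$ and $b_1,\dots,b_m\in Y$ uniformly, all independently. Whenever $(a_i,b_j)\in U$, put $(i,j)$ into $F(U,m)$ with probability $L/\deg a_i$, again independently. For $(x,y)\in U$ we get
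\[ \Pr\bigl[(i,j)\in F(U,m),\ a_i=x,\ b_j=y\bigr]=\frac{\deg x}{|U|}\cdot\frac1{|Y|}\cdot\frac{L}{\deg x}=\frac{\rho}{|U|}. \]
Independent demands depend on disjoint random choices, which gives the following property.
\begin{quote}
$(*)$ A fixed matching of size $t$ in $[m]\times[m]$ is contained in $F(U,m)$ with probability $\rho^t$. Conditioned on this, its $t$ pairs of points are independent and uniform in $U$.
\end{quote}
In particular, the expected number of demands is $m^2\rho$.

\subsection{Small lens density gives popular points}
We return to $\eta=0$. Call $R\subseteq X$ an \emph{$(\eps,\eps')$-representative set} for $P\times Y$ if for every $z\in X$ there is $z'\in R$ such that, for all $(x,y)\in P\times Y$, $z\in I_\eps(x,y)$ implies $z'\in I_{\eps'}(x,y)$.

\begin{lemma}\label{lem:popular}
Let $\sigma=\sigma_\eps(n)$ and let $t$ be a positive integer. Suppose that for all $P,Y$ of at most $n$ points, $P\times Y$ has an $(\eps,\eps')$-representative set of size at most $e^t/n$. Then $X$ is $120\sigma^2t^3$-crowded for $(\eps',0)$.
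\end{lemma}
\begin{proof}
Let $\beta=120\sigma^2t^3$, let $U\subseteq P\times Y$ be $L$-rich with $L\ge\beta$, and let $R$ be the representative set. Assume that every point lies in the $\eps'$-lenses of less than a fraction $\rho/\beta$ of $U$. Sample $F=F(U,m)$ with $m=\lceil3\sigma t^2/\rho\rceil$. Note that $m\rho\le4\sigma t^2$, and that $m\le|Y|\le n$ because $L\ge3\sigma t^2$.

Fix $z'\in R$. By $(*)$, the expected number of matchings of size $t$ in $F$ whose $\eps'$-lenses all contain $z'$ is at most
\[ \frac{m^{2t}}{t!}\left(\frac{\rho^2}{\beta}\right)^t\le\left(\frac et\cdot\frac{16\sigma^2t^4}{\beta}\right)^t=\left(\frac{16e}{120}\right)^t\le e^{-t}. \]
By a union bound over $R$, with probability at least $1-1/n$ the overlap of $F$ (for $\eps$-lenses) is less than $t$, in which case $|F|\le\sigma t^2m$. In any case $|F|\le m^2\le mn$. Taking expectations gives $m^2\rho\le\sigma t^2m+m\le2\sigma t^2m$, contradicting the choice of $m$.
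\end{proof}

A finite space is its own representative set. In general, we need the following lemma. The second half of its proof is the disambiguation argument of Alon, Hanneke, Holzman and Moran~\cite{AHHM21} for partial concept classes.

\begin{lemma}\label{lem:representatives}
Let $\eps\in(0,1]$, $1+\eps'=(1+\eps)^3$ and $\sigma=\sigma_\eps(n)$. If $|P|,|Y|\le n$, then $P\times Y$ has an $(\eps,\eps')$-representative set $R$ with $\log|R|=\Oh(\sigma\log^4(n/\eps))$.
\end{lemma}
\begin{proof}
Let $\Lambda$ consist of the numbers $i\eps|xy|/2$ for $(x,y)\in P\times Y$ and integers $0\le i\le\lceil4/\eps\rceil$. A \emph{test} is a pair $(w,r)\in(P\cup Y)\times\Lambda$. There are $M=\Oh(n^3/\eps)$ tests. A point $z$ answers $1$ to the test if $|zw|\le r$, answers $0$ if $|zw|>(1+\eps)r$, and otherwise gives no answer. A set of tests is \emph{shattered} by $Z\subseteq X$ if every $0/1$ pattern on it is the list of answers of some point of $Z$. Let $V$ be the largest size of a set shattered by $X$.

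\begin{claim*}
$V=\Oh(\sigma\log^2n)$.
\end{claim*}
Two tests with the same point $w$ cannot be shattered, so $V\le2n$. Assume $V\ge1$ and take $m=\lceil V/2\rceil\le n$ shattered tests $(b_j,r_j)$. Let $u=\lceil2\log m\rceil+2$. A uniformly random subset of $[m]\times[m]$ contains $K_{u,u}$ with probability at most $m^{2u}2^{-u^2}<\frac12$. Hence some $F\subseteq[m]\times[m]$ has at least $m^2/2$ edges and no $K_{u,u}$. For each $i$, choose a point $a_i$ that answers $1$ to test $j$ if $(i,j)\in F$ and $0$ otherwise.

Suppose that $z$ lies in the lenses of a matching of size $2u$ in this demand graph. Sort its demands $(i,j)$ by increasing $|a_iz|$. If $(i,j)$ is in the first half and $(i',j')$ is in the second, then
\[ |a_ib_{j'}|\le|a_iz|+|zb_{j'}|\le|a_{i'}z|+|zb_{j'}|\le(1+\eps)|a_{i'}b_{j'}|\le(1+\eps)r_{j'}. \]
Thus $(i,j')\in F$, and $F$ contains $K_{u,u}$. So the overlap is less than $2u$ and $\sigma\ge m/(8u^2)$, which proves the claim.

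Let $\sh(Z)$ be the number of sets of tests shattered by $Z$, with $\sh(\emptyset)=0$. For a fixed test, let $Z_0,Z_1$ be the points of $Z$ that answer $0$ and $1$. Then $\sh(Z)\ge\sh(Z_0)+\sh(Z_1)$. Indeed, sets shattered by $Z_0$ or $Z_1$ do not contain the test, and adding the test to a set shattered by both gives a set shattered by $Z$.

We assign a \emph{code} in $\{0,1\}^M$ to every $z\in X$. Start with $Z=X$ and go through the tests in a fixed order. At each test, let $b$ maximise $\sh(Z_b)$, with $b=0$ in case of a tie. If $z$ answers $1-b$, write $1-b$ and replace $Z$ by $Z_{1-b}$; call this a correction. Otherwise write $b$ and keep $Z$. The code agrees with all answers of $z$. Each correction at least halves $\sh(Z)$, and $z$ stays in $Z$, so there are at most $\log\sh(X)\le V\log(M+1)$ corrections. Their positions determine the code. Hence there are at most $(M+1)^{V\log(M+1)}$ codes, and we let $R$ contain one point for each.

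Finally, let $z\in I_\eps(x,y)$ and let $z'\in R$ have the same code. Rounding up $|xz|$ and $|zy|$ gives $r,r'\in\Lambda$ with $r+r'\le(1+2\eps)|xy|$. As $z$ answers $1$ to $(x,r)$ and $(y,r')$, the point $z'$ answers $0$ to neither. Therefore $|xz'|+|z'y|\le(1+\eps)(1+2\eps)|xy|\le(1+\eps')|xy|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
The bound on $\sigma$ is Lemma~\ref{lem:obstruction}. For (i), Lemma~\ref{lem:representatives} lets us apply Lemma~\ref{lem:popular} with $t=\Oh(\sigma\log^4(n/\eps))$. For (ii), apply it with $R=X$, $\eps'=\eps$ and $t=\lceil\ln(nN)\rceil$. In both cases Lemma~\ref{lem:hierarchy} gives the labelling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:trees} with $\gamma=\eps/28$ gives $\tc_\eps(n)=\Oh(\hub_{\eps/2}(n)\log n\log\frac2\eps)$ for $\eps\le1$. Together with~\eqref{eq:sptc} and Lemma~\ref{lem:obstruction}, this passes both kinds of bound from $\hub$ to $\tc$, from $\tc$ to $\spa$, and from $\spa$ to $\sigma$. Since $(1+\frac{\eps}{6k})^{3k}\le1+\eps$, Theorem~\ref{thm:tradeoff} closes the cycle with
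\[ \hub_\eps(n)=\Oh\bigl(kn^{1/k}\,\sigma_{\eps/(6k)}(n)^5\log^{13}(kn/\eps)\bigr). \]
For the first statement let $k$ be an arbitrarily large constant, and for the second let $k=\lceil\log n\rceil$.
\end{proof}

\section{Lower bounds}\label{sec:lower}
\subsection{The square is necessary}
We use, with minor changes, the layered graph with which Kosowski, Uzna\'nski and Viennot~\cite{KUV19} bounded exact hub labellings from below. We show that a polynomially weaker bound survives a constant stretch.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Fix an even integer $b$ with $b^{c/2}\ge8$, let $\eps=c/(3b^2)$, and let $\ell$ be large. The vertex set is $\{0,\dots,2\ell\}\times[b]^\ell$. Gap $g$ lies between layers $g-1$ and $g$, and gaps $i$ and $\ell+i$ belong to coordinate $i\in[\ell]$. Across such a gap, join vectors $v,v'$ that agree outside coordinate $i$ by an edge of length $b^2+(v_i-v_i')^2$. There are $N=(2\ell+1)b^\ell$ vertices and at most $bN$ edges. Any $m$ vertices can use either their complete graph or the whole graph as an exact spanner, so $\spa_0(N)\le\sqrt{bN}$.

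Consider a walk from $(0,x)$ to $(2\ell,y)$, where $x\equiv y\pmod2$, and let $\mu=(x+y)/2$. It crosses every gap an odd number of times. If it crosses both gaps of coordinate $i$ once, with intermediate value $w$, then these crossings cost
\[ 2b^2+(x_i-y_i)^2/2+2(w-\mu_i)^2. \]
Otherwise the crossings of these two gaps cost at least $4b^2$. Call $i$ \emph{regular} if both gaps are crossed once and $w=\mu_i$. A shortest walk has only regular coordinates and length at most $3b^2\ell$, and each irregular coordinate costs at least $2$ extra. So a walk of stretch $1+\eps$ has at most $c\ell/2$ irregular coordinates.

In a hub labelling of size $L$, the pair has a common hub $(j,v)$ on such a walk. If $j\le\ell$, then for regular $i$ we have $v_i=\mu_i$ when $i\le j$ and $v_i=x_i$ when $i>j$. Thus the hub and $y$ determine the regular coordinates of $x$, and we charge the pair to this hub of $(2\ell,y)$. If $j>\ell$, the hub and $x$ similarly determine the regular coordinates of $y$, and we charge the hub of $(0,x)$. Each of the at most $2b^\ell L$ label entries is charged at most $2^\ell b^{c\ell/2}$ times, and there are $(b^2/2)^\ell$ pairs. Hence $L\ge\frac12(b^{1-c/2}/4)^\ell\ge2^{\ell-1}b^{(1-c)\ell}\ge N^{1-c}$.
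\end{proof}

\subsection{The dependence on the stretch is necessary}
We build a tower of graphs in which a point set can span many edges on one level only if it shrinks on the level above. A \emph{$K$-lift} of a graph replaces every vertex by $K$ \emph{children} and every edge by a perfect matching between the children of its ends. Lifts preserve degrees and bipartiteness and do not decrease the girth.

\begin{lemma}\label{lem:tower}
Let $k\ge2$, $D\ge12$ and $K=D^{10}$. There are $D$-regular bipartite graphs $G_0,\dots,G_k$ such that $G_0$ has at most $D^{2k}$ vertices, and for each $j\ge1$ the graph $G_j$ is a $K$-lift of $G_{j-1}$ with the following property: any $S\subseteq V(G_j)$ that contains at most $D$ children of each vertex spans at most $3|S|$ edges.
\end{lemma}
\begin{proof}
Erd\H{o}s and Sachs~\cite{ES63} give a $D$-regular graph of girth more than $k$ with at most $D^{k+1}$ vertices. Let $G_0$ be its bipartite double cover. Given $G_{j-1}$, choose the matchings of $G_j$ independently and uniformly. If some $S$ violates the property, then a connected one does. It contains a cycle, so its size $v$ exceeds $k$.

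We can specify $S$ by an ordered rooted spanning tree, the vertex of $G_{j-1}$ under each of its nodes, and a child of each such vertex. This leaves at most $|V(G_{j-1})|(4DK)^v\le(4D^3K^2)^v$ candidates. In a candidate with at most $D$ children of each vertex, at most $vD^2/2$ pairs lie over edges of $G_{j-1}$. Any $3v$ of them are all edges with probability at most $(K-D)^{-3v}\le(2/K)^{3v}$, and they can be chosen in at most $(eD^2/6)^{3v}$ ways. So the candidate spans $3v$ edges with probability at most $(D^2/K)^{3v}$. The total failure probability is at most $\sum_{v\ge1}(4D^9/K)^v<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Add a level $G_{-1}$ consisting of one edge, whose ends are the parents of the two sides of $G_0$. The space is the union of all levels. Edges within a level have length $1$, and each vertex is joined to its parent by an edge of length $\eps/2$. Thus there are two trees, one for each side, joined by unit edges, and there are $n\le D^{13k}$ points.

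Both trees have diameter at most $(k+1)\eps\le2$. So distances within a side are tree distances, and points $a,b$ on opposite sides have a shortest path with exactly one unit edge $a'b'$. Take this edge on the smallest possible level. If $a'$ were not an ancestor of $a$ (counting $a$ itself), then moving the edge to the parents of $a'$ and $b'$ would save $\eps/2$ on the side of $a$ and lose at most $\eps/2$ on the other. The same holds for $b'$, so $a'$ and $b'$ are ancestors of $a$ and $b$.

\emph{Spanners.} Given a set $Q$, let $Q_j$ be its set of ancestors on level $j$. Take the tree edges between ancestors and the edge of $G_{-1}$. For $j\ge1$, call a vertex of $Q_{j-1}$ \emph{heavy} if it has more than $D$ children in $Q_j$. Take all edges of $G_{j-1}$ at heavy vertices; there are at most $|Q_j|$. Also take the edges of $G_j$ between vertices of $Q_j$ whose parents are not heavy; by Lemma~\ref{lem:tower} there are at most $3|Q_j|$. This is $\Oh(k|Q|)$ edges in total. For $a,b\in Q$ on opposite sides, we have taken the edge $a'b'$ or the edge between its parents, so the error is at most $\eps\le\eps|ab|$.

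\emph{Labellings.} Let $ab$ be an edge of $G_k$, and let $z$ be a common hub with $|az|+|zb|\le1+k\eps$. Say that $z$ is on the side of $a$, and let $u$ be their lowest common ancestor. Writing $\lev$ for the level,
\[ |az|+|zb|\ge\tfrac\eps2\bigl(k+\lev z-2\lev u\bigr)+1+\tfrac\eps2(k-\lev z)=1+\eps(k-\lev u). \]
Hence $\lev u\ge0$, so $a$ and $z$ have the same ancestor in $G_0$. The neighbours of $b$ in $G_k$ have distinct ancestors in $G_0$, which means that $b$ and its hub $z$ determine the edge $ab$. The vertices of $G_k$ therefore have at least $D/2\ge\frac12n^{1/(13k)}$ hubs on average.
\end{proof}

\section{Applications}\label{sec:apps}
In our applications the candidate hubs are explicit, so we can avoid the union bound of Lemma~\ref{lem:popular}. Fix $\eps,\eta\ge0$ and the corresponding lenses $I$. Suppose that each pair of points $e$ has a set $N(e)\subseteq X$ of at most $M$ \emph{portals}, where $M\ge1$. Two pairs \emph{conflict} if the lens of one contains a portal of the other. A demand graph is \emph{conflict-free} if no two independent demands conflict.

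\begin{lemma}\label{lem:portals}
Let $\delta\ge1$. If for all $m$ every conflict-free demand graph of order $m$ has at most $\delta m$ demands, then $X$ is $18\delta^2M$-crowded for $(\eps,\eta)$.
\end{lemma}
\begin{proof}
Let $U$ be $L$-rich, and let $\phi$ be the largest fraction of its lenses that contain one point. Two independent uniform pairs of $U$ conflict with probability at most $2M\phi$. Sample $F(U,m)$ with $m=\lceil2\delta/\rho\rceil\le3\delta/\rho$. By $(*)$, the expected number of conflicts between independent demands is at most $m^4\rho^2M\phi$. Deleting one demand per conflict leaves a conflict-free graph, so
\[ m^2\rho-m^4\rho^2M\phi\le\delta m\le m^2\rho/2. \]
It follows that $\phi\ge1/(2m^2\rho M)\ge\rho/(18\delta^2M)$.
\end{proof}

\subsection{Non-positive curvature}
Hadamard manifolds are CAT(0) spaces homeomorphic to $\Reals^d$. In a CAT(0) space geodesics are unique, balls are convex, and the distance between two constant-speed geodesics is a convex function of time~\cite{BH99}. We use three further results.
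\begin{itemize}
\item Every piecewise linear embedding of $K_6$ in $\Reals^3$ has two disjoint triangles with odd linking number (Conway and Gordon~\cite{CG83}, Sachs~\cite{Sac83}).
\item A graph with $v$ vertices and no $K_6$ minor has at most $4v$ edges (Mader~\cite{Mad68}).
\item For every $r>0$, an $n$-point metric space has a family of clusters of diameter $\Oh(r\log n)$ such that every ball of radius $r$ lies in a cluster and every point lies in $\Oh(\log n)$ clusters (Awerbuch and Peleg~\cite{AP90}).
\end{itemize}

\begin{lemma}\label{lem:linking}
Let $X$ be a CAT(0) space with a continuous injection into $\Reals^3$, and let $0<\eta\le\Delta$. Every closed ball of radius $\Delta$ in $X$ is $\Oh(\Delta^2/\eta^2)$-crowded for $(0,\eta)$.
\end{lemma}
\begin{proof}
Let $o$ be the centre. For a pair $e$ of points in the ball, let $\gamma_e\colon[0,1]\to X$ be its geodesic, and let $c_e(u,v)$ be the point at fraction $v$ of the geodesic from $o$ to $\gamma_e(u)$. The image $C_e$ of $c_e$ lies in the ball and contains $\gamma_e$. By convexity,
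\[ |c_e(u,v)\,c_e(u',v')|\le2\Delta|u-u'|+\Delta|v-v'|. \]
The image of a grid therefore gives $\Oh(\Delta^2/\eta^2)$ portals such that every point of $C_e$ is within distance $\eta/2$ of one. If $\gamma_{e'}$ meets $C_e$, then one of these portals lies in the lens of $e'$.

Let $F$ be a conflict-free demand graph of order $m$ in the ball. Then $\gamma_{e'}$ misses $C_e$ whenever $e,e'\in F$ are independent. Suppose that $F$ has a $K_6$ minor with branch sets $B_1,\dots,B_6$. Fix an index in each branch set. For $u\neq v$, join the fixed indices of $B_u$ and $B_v$ by a path of $F$ inside $B_u\cup B_v$. Replacing demands by their geodesics and applying the injection gives a continuous map from $K_6$ to $\Reals^3$.

Two disjoint triangles of $K_6$ correspond to closed walks in $F$ with no common index. The curve of the first contracts to $o$ within the union of the sets $C_e$ of its demands, and the curve of the second avoids this union. So their images in $\Reals^3$ are disjoint and have linking number zero. A sufficiently close approximation of the map by a piecewise linear embedding has the same linking numbers, which is impossible. Hence $F$ has no $K_6$ minor and $|F|\le8m$. Now apply Lemma~\ref{lem:portals}.
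\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hadamard}]
Let $\gamma=\eps/14$ and $k=\lceil\log n\rceil$, and fix $r>0$. Cover the point set by clusters for balls of radius $2r$. Each cluster lies in a ball of $X$ of radius $\Delta=\Theta(r\log n)$. By Lemma~\ref{lem:linking} with $\eta=\gamma r/k$, this ball is $\Oh(\eps^{-2}\log^4n)$-crowded for $(0,\eta)$. Lemma~\ref{lem:hierarchy} serves all pairs in the cluster with additive error $\gamma r$, using $\Oh(\eps^{-2}\log^6n)$ hubs per point. Over all clusters, each point gets $\Oh(\eps^{-2}\log^7n)$ hubs. Lemma~\ref{lem:trees} with $\tau=1$ gives the tree cover, and~\eqref{eq:sptc} gives the spanner.

For the lower bound, view $\Hyp^2$ as a subspace of $\Hyp^{d-2}$. Let $p_1,\dots,p_m$ be equally spaced on a circle of radius $r$ around $o\in\Hyp^2$. For $i\neq i'$ we have $|p_ip_{i'}|\ge2r-\Oh_m(1)$. Take $a_i=(p_i,o)$, $b_j=(o,p_j)$ and all $m^2$ demands; each has length $\sqrt2\,r$. If the lenses for stretch $\tau$ of independent demands $(i,j)$ and $(i',j')$ share a point, then the triangle inequality gives
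\[ 4r-\Oh_m(1)\le|a_ia_{i'}|+|b_jb_{j'}|\le2\sqrt2\,\tau r. \]
This fails for large $r$. So the overlap is $1$, and by Lemma~\ref{lem:obstruction} these $2m$ points need $m^2-2m$ edges.
\end{proof}

\subsection{Minor-free graphs}
\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Let $X$ be the vertex set of the graph $G$, let $k=\lceil\log n\rceil$ and let $\eps'=\eps/(2k)$. Break ties by an infinitesimal perturbation, so that each pair $e$ has a unique shortest path, of length $|e|$ say. Choose $\Oh(1/\eps')$ portals on it such that every vertex of the path is within $\eps'|e|/2$ of one. If the paths of $e$ and $e'$ meet and $|e|\le|e'|$, then the $\eps'$-lens of $e'$ contains a portal of $e$. So independent demands of a conflict-free graph $F$ have disjoint paths.

Let $F$ have order $m$. Repeatedly delete indices of degree at most one, which loses at most $2m$ demands, and call the remainder $F'$. We show that $F'$ is a minor of $G$. The demands of $F'$ whose paths pass through a given vertex $v$ pairwise share an index. Since $F'$ is bipartite, if there are at least two of them, they all share one index $i$, and we say that $i$ \emph{owns} $v$. Every index owns its own point, as it has degree at least two. If $i$ owns $v$, then all paths through $v$ coincide between $v$ and the point of $i$, so $i$ owns this whole subpath. Thus the sets owned by the indices are disjoint and connected. The path of a demand $(i,j)$ consists of a prefix owned by $i$, a suffix owned by $j$, and in between only vertices that lie on no other path. This is a minor model of $F'$.

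Graphs without a $K_h$ minor have average degree $\Oh(h\sqrt{\log h})$~\cite{Kos84,Tho84}, so $|F|=\Oh(mh\sqrt{\log h})$. By Lemma~\ref{lem:portals}, $X$ is $\Oh(h^2\log h/\eps')$-crowded for $(\eps',0)$. Lemma~\ref{lem:hierarchy} gives the stated size, with stretch $(1+\eps')^{k-1}\le1+\eps$. Its greedy steps only need the distance matrix of $G$, so they take polynomial time.

The graphs of Theorem~\ref{thm:lower}(i) have $\Oh(N)$ edges and therefore exclude $K_h$ for some $h=\Oh(\sqrt N)$. Using that theorem with $c/4$ in place of $c$, they need size $\Omega(h^{2-c/2})$ at a fixed stretch greater than $1$. This proves the last statement.
\end{proof}

\subsection{Approximate nearest neighbours and spanners without Steiner points}
The reductions that~\cite{KW25} applies to bipartite spanners need only a hub labelling, so they extend to every space covered by Theorem~\ref{thm:main}.

\begin{theorem}
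Suppose that $\spa_\eps(n)=n^{o(1)}$ for every fixed $\eps>0$. Then for every fixed $\eps>0$, each set $P$ of $n$ points has a $(2+2\eps)$-spanner without Steiner points that has $n^{1+o(1)}$ edges. After preprocessing $P$, one can also maintain a Steiner $(1+\eps)$-spanner of a changing set $S\subseteq P$, and find a $(1+\eps)$-approximate nearest neighbour in $S$ of any $q\in P\setminus S$, in $n^{o(1)}$ time per operation.
\end{theorem}
\begin{proof}
Take a hub labelling of stretch $1+\eps$ and size $n^{o(1)}$. Replace each hub $z$ by the closest point $z'\in P$ that has $z$ as a hub. If $p$ and $q$ share $z$, then $|pz'|+|z'q|\le|pz|+|zq|+2|zz'|\le2(|pz|+|zq|)$, which gives the first statement. For the second, the edges from the points of $S$ to their hubs form the spanner. Each hub keeps its neighbours in a heap ordered by distance. A query $q$ returns the point $p$ that minimises $|qz|+|zp|$, where $z$ ranges over the hubs of $q$ and $p$ is the top of the heap of $z$.
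\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that near-linear Steiner spanners, small hub labellings and small tree covers exist in exactly the same metric spaces, namely those of small lens density. The following problems remain open.
\begin{itemize}
\item Does the quadratic bound of Theorem~\ref{thm:tradeoff}(ii) hold in infinite spaces, with $\log(n/\eps)$ in place of $\log N$?
\item Do three-dimensional Hadamard manifolds have Steiner spanners with $\Oh(n/\eps)$ edges, matching the Euclidean lower bound?
\item Does Theorem~\ref{thm:main} have an analogue for emulators and for trees whose Steiner vertices need not lie in the space?
\item In which spaces can the hubs of a new point be found in polylogarithmic time, without knowing the candidate points in advance?
\end{itemize}

\end{document}
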